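\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[width=16.00cm, height=24.00cm]{geometry}
\usepackage{amsfonts, amssymb, amsmath, amsthm}
\usepackage{hyperref}

\title{Cyclic Dirichlet series and complete systems of dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\re}{Re}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{ej}[teo]{Example}
\newtheorem{obs}[teo]{Remark}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\E{\mathbb{E}}
\def\HH{\mathcal{H}}
\def\eps{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
We study the problem of Wintner and Beurling, which asks for which functions $\varphi=\sum a_n\sqrt2\sin(\pi nx)$ the dilations $\varphi(mx)$, $m\ge1$, are complete in $L^2(0,1)$. We solve it for every $\varphi$ such that $\sum|a_n|^2e^{c\sqrt{\log n}}<\infty$ for some $c>0$, and so for all H\"older functions and all functions of bounded variation. The system is then complete if and only if the Bohr lift of $\sum a_nn^{-s}$ has no zeros, and if and only if this series is invertible in the algebra $\HH_+$ of translated Dirichlet series. Moreover, we find the exact range of this criterion. For a regular weight $\omega$, it holds for all series with $\sum|a_n|^2e^{2\omega(\log n)}<\infty$ precisely when $\int^\infty\omega(t)t^{-3/2}dt=\infty$.\\
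We also prove a division theorem in $\HH_+$, and use it to decide when one function of positive smoothness lies in the closed span of the dilations of another. Finally, we show that a function of bounded variation with a jump at an irrational point never generates a complete system. This finishes the classification of step functions and settles Kozlov's problem: the dilations of $\mathbf 1_{(0,r)}$ are complete only for $r=\frac12,\frac23,1$.
\end{abstract}

\footnotetext[0]{\textit{Keywords:} Dirichlet series, Hardy space, cyclic vector, dilation system, Fr\'echet algebra, quasi-analyticity\\
\textit{2020 Mathematics subject classification:} Primary: 42C30, 30B50. Secondary: 47A16, 46J15, 30D60, 11L20}

\section{Introduction}

A Dirichlet series $f=\sum a_nn^{-s}$ is a function of one complex variable and also, as Bohr noticed, a power series with one variable for each prime. If $\mathfrak p_1,\mathfrak p_2,\ldots$ are the primes and we put $z(n)=z_1^{\alpha_1}\cdots z_N^{\alpha_N}$ for $n=\mathfrak p_1^{\alpha_1}\cdots\mathfrak p_N^{\alpha_N}$, this power series is the \emph{Bohr lift}
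\[
F(z)=\sum_{n=1}^\infty a_nz(n)\,.
\]
The lift identifies the space $\HH^2$ of Dirichlet series with square summable coefficients, introduced by Hedenmalm, Lindqvist and Seip \cite{HLS}, with the Hardy space $H^2(\T^\infty)$. In the same way, Bayart's spaces $\HH^p$ \cite{Bayart} correspond to $H^p(\T^\infty)$; see \cite{DGMS}.\\

One of the reasons for introducing $\HH^2$ was a problem raised by Wintner \cite{Wintner} in 1944 and by Beurling \cite{Beurling} in 1945. Take $\varphi\in L^2(0,1)$ and extend it to an odd function of period $2$. The problem is to decide when the dilations $\varphi(mx)$, $m=1,2,\ldots$, span a dense subspace of $L^2(0,1)$. We then say that $\varphi$ is \emph{complete}. The unitary map
\begin{equation}\label{unitary}
\varphi=\sum a_n\sqrt2\sin(\pi nx)\longmapsto f=\sum a_nn^{-s}
\end{equation}
sends $\varphi(mx)$ to $m^{-s}f$. Let $[f]$ be the closure in $\HH^2$ of the products $Pf$, with $P$ a Dirichlet polynomial. Then $\varphi$ is complete if and only if $f$ is \emph{cyclic}, that is, $[f]=\HH^2$.

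A necessary condition goes back to Beurling. Call $f$ \emph{zero-free} if, for every $N$, the function $F_N(z)=F(z_1,\ldots,z_N,0,0,\ldots)$ has no zeros in the open polydisc $\D^N$. Every cyclic series is zero-free. The converse fails, as a singular inner function of $2^{-s}$ shows. One is then led to ask: `for which functions are the zeros the only obstruction to completeness?'

Neuwirth, Ginsberg and Newman \cite{NGN} proved that this is the case for trigonometric polynomials. Nikolski \cite{Nikolski} extended their result to lifts in finitely many variables that are holomorphic beyond the closed polydisc. Dan and Guo \cite{DG1} obtained it for several classes in infinitely many variables, among them certain infinite products and lifts that extend to a sufficiently large polydisc. There are also sufficient conditions for cyclicity that assume some integrability of $1/f$ from the outset \cite{HLS,Nikolski}. To our knowledge, the question has remained open for functions of bounded variation, and even for characteristic functions of intervals.\\

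Our aim is to answer it with the weakest possible decay of the coefficients. The starting point is the space
\[
\HH_+=\Big\{\sum a_nn^{-s}\colon \sum|a_n|^2n^{-2\sigma}<\infty\text{ for every }\sigma>0\Big\}
\]
of Fern\'andez Vidal, Galicer, Mereb and Sevilla-Peris \cite{FGMS}, who showed that, unlike $\HH^2$, it is an algebra. In Section~\ref{sec:div} we prove that divisibility in $\HH_+$ is governed by the zeros of the lifts alone. In particular, the invertible elements are exactly the zero-free series. For series $f\neq0$ and $g$ whose coefficients are square summable against a positive power of $n$, we deduce that $g\in[f]$ if and only if $f$ divides $g$ in $\HH_+$.

Section~\ref{sec:cyc} contains our main result, Theorem~\ref{main}. If $f\in\HH^2$ satisfies the Carleman condition $\sum_k\|f^{(k)}\|_2^{-1/(2k)}=\infty$, then
\[
f\text{ is cyclic}\iff f\text{ is outer}\iff f\text{ is zero-free}\iff 1/f\in\HH_+\,.
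\]
The condition holds as soon as $\sum|a_n|^2e^{c\sqrt{\log n}}<\infty$ for some $c>0$. This is much weaker than any positive Sobolev regularity of $\varphi$. The key step is to show that if a zero-free series has all its derivatives in $\HH^2$, then these derivatives belong to $[f]$. In Section~\ref{sec:opt} we determine exactly which regular weights on the coefficients make the criterion valid. The threshold turns out to be the same as for a single prime. Below it the zeros no longer decide the matter, and we do not characterise cyclicity there.\\

The best known special case of the problem is due to Kozlov \cite{Kozlov}, who asked in 1950 for which $0<r\le1$ the function $\mathbf 1_{(0,r)}$ is complete. Dan and Guo \cite{DG2} answered this for rational $r$ and, more generally, described the complete step functions with rational jumps. In Section~\ref{sec:step} we rule out irrational jumps for every function of bounded variation. This gives the description of all complete step functions and the full answer to Kozlov's question.\\

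We close the introduction with some notation. We write $\C_\theta=\{\re s>\theta\}$, $\C_+=\C_0$, and $\D(a,r)$ for the open disc with centre $a$ and radius $r$. The translate $\sum a_nn^{-\sigma}n^{-s}$ of $f$ is denoted by $f_\sigma$ (this is $f_{1/\sigma}$ in the notation of \cite{FGMS}), and $f^{(k)}=\sum a_n(-\log n)^kn^{-s}$. The set $\mathcal P_N$ consists of the integers with no prime factor larger than $\mathfrak p_N$, and $f^{[N]}=\sum_{n\in\mathcal P_N}a_nn^{-s}$. For $\chi\in\T^\infty$ we put
\[
f^{[N]}_\chi(s)=\sum_{n\in\mathcal P_N}a_n\chi(n)n^{-s}=F_N(\chi_1\mathfrak p_1^{-s},\ldots,\chi_N\mathfrak p_N^{-s})\,.
\]
Integrals in $\chi$ are taken with respect to the Haar probability measure, and $\|\cdot\|_p$ is the norm of $\HH^p$ or of $L^p(\T^\infty)$. We identify $f\in\HH^2$ with its lift $F\in H^2(\T^\infty)$. The maps $f\mapsto f^{[N]}$ and $f\mapsto f(\cdot+s)$, for $\re s\ge0$, are contractions on each $\HH^p$ with $1\le p<\infty$.

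\section{Division in the algebra $\HH_+$}\label{sec:div}

We need the following facts from \cite[Proposition~2.2, Theorem~2.5 and Proposition~3.2]{FGMS}; the first one rests on Bayart's hypercontractivity theorem \cite{Bayart}. For all $\sigma>0$ and $1\le p<\infty$, the expression $\|f_\sigma\|_p$ is a continuous seminorm on $\HH_+$. The space $\HH_+$ is a Fr\'echet--Montel space with a continuous product. If $f\in\HH_+$, then $F_N$ is holomorphic on $\D^N$ for every $N$.

\begin{teo}\label{division}
Let $f,g\in\HH_+$, with $f\ne0$, have lifts $F$ and $G$. Then $g\in f\HH_+$ if and only if, for every $N$, there is a holomorphic function $Q_N$ on $\D^N$ with $G_N=F_NQ_N$. Moreover, the ideal $f\HH_+$ is closed. In particular, $f$ is invertible in $\HH_+$ if and only if it is zero-free.
\end{teo}

The idea is to estimate the quotient along each curve $s\mapsto(\chi_j\mathfrak p_j^{-s})_j$. This costs a large power of a local maximum, which we can afford because these maxima have moments of all orders.

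\begin{obs}\label{moments}
Let $f\in\HH_+$, let $\Delta\subset\C_+$ be compact and let $1\le p<\infty$. Choose a compact neighbourhood $\Delta'$ of $\Delta$ contained in some $\C_\delta$ with $\delta>0$. By subharmonicity, $\max_\Delta|u|^p$ is at most a constant times the area integral of $|u|^p$ over $\Delta'$, for every $u$ holomorphic on $\C_+$. Fubini's theorem gives
\begin{equation}\label{mom}
\sup_N\int_{\T^\infty}\max_\Delta\big|f^{[N]}_\chi\big|^p\,d\chi\le C\|f_\delta\|_p^p<\infty\,.
\end{equation}
Suppose also that $f\neq0$, and let $a_m$ be its first non-zero coefficient. Since $a_n=O(n)$, there is $A\ge2$ with $\sum_{n>m}|a_n|n^{-A}\le\frac12|a_m|m^{-A}$. Hence
\begin{equation}\label{centre}
\big|f^{[N]}_\chi(A)\big|\ge\tfrac12|a_m|m^{-A}
\end{equation}
for every $\chi$ and every $N$ with $m\in\mathcal P_N$.
\end{obs}

\begin{lem}\label{quotient}
Given $0<r<R$ and $c>0$ there is $K>0$ with the following property. Let $A\in\R$ and $M\ge2$. Let $u,v$ be holomorphic near $\overline\D(A,R)$ and bounded by $M$ on this disc, and assume that $|u(A)|\ge c$.
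\begin{enumerate}
\item If $v/u$ is holomorphic on $\D(A,R)$, then $|v/u|\le M^K$ on $\overline\D(A,r)$.
\item If $v/u$ is holomorphic on $\D(A,R)\cap\C_+$, and both $0$ and $\sigma>0$ lie in $\overline\D(A,r)$, then $|u(0)\,(v/u)(\sigma)|\le M^K$.
\end{enumerate}
\end{lem}

\begin{proof}
The constants $K_i$ depend only on $r,R,c$. Put $r'=(r+R)/2$. Let $B$ be the product of the Blaschke factors
\[
b_\rho(s)=\frac{R(s-\rho)}{R^2-(\bar\rho-A)(s-A)}
\]
over the zeros $\rho$ of $u$ in $\D(A,r')$, counted with multiplicity, and let $d$ be their number. The function $h=u/B$ is bounded by $M$, by the maximum principle. So $c\le|u(A)|\le(r'/R)^dM$, which gives $d\le K_1\log M$. Also, $h$ has no zeros in $\D(A,r')$ and $|h(A)|\ge c$. Harnack's inequality for $\log(M/|h|)$ gives $|h|\ge M^{-K_2}$ on $\overline\D(A,r)$.

In the first case $v/B$ is holomorphic and bounded by $M$, so $|v/u|\le M^{1+K_2}$ on $\overline\D(A,r)$.

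In the second case write $B=B_+B_-$, where $B_+$ collects the zeros with $\re\rho>0$. Then $v/B_+$ is holomorphic and bounded by $M$. If $\re\rho\le0$ we have $|\rho|\le|\sigma-\rho|$, and hence $|b_\rho(0)/b_\rho(\sigma)|\le2R/(R-r)$. Therefore
\[
|u(0)\,(v/u)(\sigma)|=|B_+(0)h(0)|\,\Big|\frac{B_-(0)}{B_-(\sigma)}\Big|\,\frac{|(v/B_+)(\sigma)|}{|h(\sigma)|}\le M^{2+K_2}\Big(\frac{2R}{R-r}\Big)^{K_1\log M}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{division}]
The condition is clearly necessary. Assume that it holds, take $m$ and $A$ as in Remark~\ref{moments}, and consider only those $N$ with $m\in\mathcal P_N$. Then $F_N\not\equiv0$, so $Q_N$ is unique and $Q_{N+1}(z,0)=Q_N(z)$. Thus the $Q_N$ come from a single formal Dirichlet series $q=\sum c_nn^{-s}$, and $fq=g$.

Fix $0<\sigma<1$ and put $r=A-\sigma$, $R=A-\sigma/2$ and
\begin{equation}\label{MN}
M_N(\chi)=2+\max_{\overline\D(A,R)}\big|f_\chi^{[N]}\big|+\max_{\overline\D(A,R)}\big|g_\chi^{[N]}\big|\,.
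\end{equation}
By \eqref{centre} and the first part of Lemma~\ref{quotient}, $|q_\chi^{[N]}(\sigma)|\le M_N(\chi)^K$, where $K\geq1$ does not depend on $N$, $\chi$ or $g$. Parseval's identity and \eqref{mom} yield, for some $\delta>0$,
\begin{equation}\label{qbound}
\sum_{n\in\mathcal P_N}|c_n|^2n^{-2\sigma}\le\int_{\T^\infty}M_N^{2K}d\chi\le C\big(1+\|f_\delta\|_{2K}+\|g_\delta\|_{2K}\big)^{2K}.
\end{equation}
Letting $N\to\infty$ we see that $q\in\HH_+$.

Suppose now that $fq_j\to g$ in $\HH_+$. By \eqref{qbound} the sequence $(q_j)$ is bounded, so a subsequence converges to some $q\in\HH_+$, and $g=fq$. Hence $f\HH_+$ is closed. The last statement is the case $g=1$.
\end{proof}

The second part of the lemma carries this over to $\HH^2$. We approximate $g$ by $f\cdot(g/f)_\sigma$, following the classical use of dilated reciprocals for polynomials (see \cite{NGN,Nikolski}).

\begin{teo}\label{span}
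Let $f=\sum a_nn^{-s}\ne0$ and $g=\sum b_nn^{-s}$ satisfy $\sum(|a_n|^2+|b_n|^2)n^{\eps}<\infty$ for some $\eps>0$. Then $g\in[f]$ if and only if $F_N$ divides $G_N$, as holomorphic functions on $\D^N$, for every $N$.
\end{teo}

\begin{proof}
By Theorem~\ref{division} the condition says that $g\in f\HH_+$. This ideal is closed and $\HH^2$ embeds continuously in $\HH_+$, so it contains $[f]$.

Conversely, let $g=fq$ with $q\in\HH_+$. Both $f$ and $g$ are translates by $\eps/2$ of elements of $\HH^2$. So they belong to $\HH^4$, and the supremum in \eqref{mom} is finite for them for every compact $\Delta\subset\C_{-\eps/2}$. For $0<\sigma\le1$ the series $q_\sigma$ is a limit of Dirichlet polynomials in $\HH^4$, and H\"older's inequality gives $fq_\sigma\in[f]$.

Take $r=A$ and $R=A+\eps/4$, and define $M_N$ by \eqref{MN}. The second part of Lemma~\ref{quotient} gives $|f_\chi^{[N]}(0)\,q_\chi^{[N]}(\sigma)|\le M_N(\chi)^K$, with $K$ independent of $\sigma$. Hence $\|(fq_\sigma)^{[N]}\|_2$ is bounded uniformly in $N$ and $\sigma$, and so is $\|fq_\sigma\|_2$. As $\sigma\to0$, each coefficient of $fq_\sigma$ tends to the corresponding coefficient of $g$. Thus $fq_\sigma\to g$ weakly, and $g\in[f]$.
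\end{proof}

\section{Cyclic Dirichlet series}\label{sec:cyc}

Taking $g=1$ in Theorem~\ref{span} already solves the completeness problem when $\varphi$ has positive Sobolev regularity. With slower decay the functions $f_\chi^{[N]}$ need not extend across the imaginary axis, and $f$ need not lie in any $\HH^p$ with $p>2$. A different argument is required.

Recall Jensen's inequality: for $f=\sum a_nn^{-s}\in\HH^2$ and every $N$,
\begin{equation}\label{jensen}
\log|a_1|\le\int_{\T^\infty}\log|F_N|\,d\chi\le\int_{\T^\infty}\log|F|\,d\chi\,.
\end{equation}
We call $f$ \emph{outer} if $a_1\neq0$ and $\int\log|F|\,d\chi=\log|a_1|$. The goal of this section is the following theorem.

\begin{teo}\label{main}
Let $f=\sum a_nn^{-s}\in\HH^2$ have all its derivatives in $\HH^2$, and assume that
\begin{equation}\label{carleman}
\sum_{k=1}^\infty\big\|f^{(k)}\big\|_2^{-\frac1{2k}}=\infty\,.
\end{equation}
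Then the following are equivalent.
\begin{enumerate}
\item $f$ is cyclic in $\HH^2$.
\item $f$ is outer.
\item $f$ is zero-free.
\item $a_1\ne0$, and the coefficients of $1/f=\sum b_nn^{-s}$ satisfy $\sum|b_n|^2n^{-\eps}<\infty$ for every $\eps>0$.
\end{enumerate}
\end{teo}

The main work lies in the next proposition, which does not use \eqref{carleman}. For a single prime it corresponds to Caughran's theorem \cite{Caughran} that the singular inner factor of a smooth function divides its derivative. No such factorisation is available in several variables.

\begin{prop}\label{derivatives}
If $f\in\HH^2$ is zero-free and all its derivatives are in $\HH^2$, then $f^{(k)}\in[f]$ for every $k$.
\end{prop}

We will approximate $f^{(k)}$ by $f\cdot(f^{(k)}/f)_\sigma$. The point is that the logarithmic derivative costs only a power of the \emph{logarithm} of the local maximum. Fix $k\ge1$ and $A\ge1$, and put $\Delta=\overline\D(A,A)$. Let $X$ be the Banach space of holomorphic functions $u$ on $\D(A,A)$ whose derivatives up to order $2k$ extend continuously to $\Delta$, with the norm
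\[
\|u\|_X=\max_{0\le j\le2k}\max_\Delta|u^{(j)}|\,.
\]

\begin{lem}\label{logder}
There is $C=C(k,A)$ such that the following holds. If $u\in X$ has no zeros in $\D(A,A)$, $|u(A)|\ge\frac12$ and $M\ge\max(2,\|u\|_X)$, then for all $0<\sigma\le1$
\begin{equation}\label{two}
\Big|\frac{u^{(k)}(\sigma)}{u(\sigma)}\Big|\le C\,\frac{(\log M)^k}{\sigma^{2k}}\qquad\text{and}\qquad\Big|u(0)\frac{u^{(k)}(\sigma)}{u(\sigma)}\Big|\le CM(\log M)^k\,.
\end{equation}
\end{lem}

\begin{proof}
The function $H=\log M-\log u$ has non-negative real part in $\D(A,A)$, and $\re H(A)\le2\log M$. By Harnack's inequality, $\re H(\sigma)\le4A\sigma^{-1}\log M$. Carath\'eodory's coefficient inequality on the disc $\D(\sigma,\sigma)\subset\D(A,A)$ then gives, for $j\geq1$,
\[
|H^{(j)}(\sigma)|\le2\,j!\,\sigma^{-j}\re H(\sigma)\le8A\,j!\,\sigma^{-j-1}\log M\,.
\]
The quotient $u^{(k)}/u$ is a fixed linear combination of products $H^{(j_1)}\cdots H^{(j_l)}$ with $j_i\geq1$ and $j_1+\dots+j_l=k$. Since $l\le k$, the first inequality follows. It implies the second one when $|u(0)|\le M\sigma^{2k}$.

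For the remaining case, let $\mathcal W$ be the family of holomorphic functions $w$ without zeros in $\D$ such that $\sup|w|=1$ and $\sup|w^{(2k)}|\le1$. We claim that
\[
\gamma:=\inf_{w\in\mathcal W}|w(0)|>0\,.
\]
Cauchy's estimates at $0$ and Taylor's formula bound $|w'|$ on $\D$ by a constant that depends only on $k$. So every sequence in $\mathcal W$ has a subsequence that converges uniformly on $\overline\D$. The limit has supremum $1$, and by Hurwitz's theorem it does not vanish at $0$. This proves the claim.

Suppose now that $|u(0)|>M\sigma^{2k}$, and let $S$ be the maximum of $|u|$ on $\overline\D(\sigma,\sigma)$. Then $S\ge|u(0)|>M\sigma^{2k}$, so the function $w(\zeta)=u(\sigma+\sigma\zeta)/S$ belongs to $\mathcal W$. Hence $|u(0)|\le S\le|u(\sigma)|/\gamma$, and the left hand side of the second inequality is at most $M/\gamma$.
\end{proof}

Next we need the local maxima to be slightly better than square integrable. For a Dirichlet polynomial $P=\sum c_nn^{-s}$ write $P_\chi(s)=\sum c_n\chi(n)n^{-s}$. The Sobolev embedding on a disc bounds $\|u\|_X^2$ by a constant times the sum of the area integrals of $|u^{(j)}|^2$ over $\Delta$, for $j\le2k+2$. Integrating in $\chi$ we get
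\begin{equation}\label{sobolev}
\int_{\T^\infty}\|P_\chi\|_X^2\,d\chi\le C\sum|c_n|^2(1+\log n)^{4k+4}\,.
\end{equation}
By density, every series $f$ for which the right hand side is finite defines an element $\chi\mapsto f_\chi$ of $L^2(\T^\infty;X)$ satisfying \eqref{sobolev}. For $j\le2k$, the function $\chi\mapsto f_\chi^{(j)}(0)$ is the lift of $f^{(j)}$. Also, $f_\chi^{[N]}\to f_\chi$ in $L^2(\T^\infty;X)$.

\begin{lem}\label{orlicz}
Let $f\in\HH^2$ have all its derivatives in $\HH^2$, and put $M(\chi)=2+\|f_\chi\|_X$. Then $M(\log M)^k\in L^2(\T^\infty)$.
\end{lem}

\begin{proof}
Split $f$ at $n=x$, where $x\ge2$. The first part has $X$-norm at most $\sum_{n\le x}|a_n|(1+\log n)^{2k}$, which is $O(\sqrt x)$ by the Cauchy--Schwarz inequality. So $M\le C_0\sqrt x+T_x$, where $T_x$ is the $X$-norm of the second part. By \eqref{sobolev}, $\|T_x\|_2\le C_L(\log x)^{-L}$ for every $L$. On the set where $M>2C_0\sqrt x$ we have $M\le2T_x$. It follows that
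\[
\int_{\{M>e^j\}}M^2\,d\chi=O(j^{-2L})\qquad(j\to\infty)
\]
for every $L$. Take $L=k+1$, multiply by $(j+1)^{2k}$ and sum over $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{derivatives}]
We may assume that $a_1=1$. Choose $A$ as in Remark~\ref{moments}, so that $|f_\chi^{[N]}(A)|\ge\frac12$ for all $N$ and $\chi$. Let $M$ be as in Lemma~\ref{orlicz} and put $M_N(\chi)=2+\|f_\chi^{[N]}\|_X$. By \eqref{sobolev}, $\sup_N\|M_N\|_2<\infty$.

The functions $f_\chi^{[N]}$ have no zeros in $\C_+$. Along a subsequence of $N$, which we now fix, they converge in $X$ to $f_\chi$ for almost every $\chi$. For these $\chi$ we have $|f_\chi(A)|\ge\frac12$, and by Hurwitz's theorem $f_\chi$ has no zeros in $\D(A,A)$. So Lemma~\ref{logder} applies both to $f_\chi^{[N]}$ and to $f_\chi$. For $0<\sigma\le1$ define
\[
q_{N,\sigma}(\chi)=\frac{(f_\chi^{[N]})^{(k)}(\sigma)}{f_\chi^{[N]}(\sigma)}\,,\qquad q_\sigma(\chi)=\frac{f_\chi^{(k)}(\sigma)}{f_\chi(\sigma)}\,.
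\]

We first fix $\sigma$ and let $N\to\infty$. Since $F_N$ has no zeros in $\D^N$, the function $q_{N,\sigma}$ extends holomorphically to a neighbourhood of $\overline\D^N$. It is therefore a uniform limit of analytic polynomials, and $Fq_{N,\sigma}\in[f]$. We have $|F|\le M$. Using the first inequality in \eqref{two}, and distinguishing the cases $M_N\le M^2$ and $M_N>M^2$, we get
\[
|Fq_{N,\sigma}|^2\le C_\sigma M^2(\log M_N)^{2k}\le C_\sigma\Big(M^2(2\log M)^{2k}+M_N(\log M_N)^{2k}\Big)\,.
\]
By Lemma~\ref{orlicz} and the bound on $\|M_N\|_2$, the sequence $(Fq_{N,\sigma})_N$ is bounded in $L^2$. It converges almost everywhere to $Fq_\sigma$, hence also weakly. This shows that $Fq_\sigma\in[f]$.

Now let $\sigma\to0$. By \eqref{jensen}, $f_\chi(0)=F(\chi)\ne0$ almost everywhere, so
\[
F(\chi)q_\sigma(\chi)=\frac{f_\chi(0)}{f_\chi(\sigma)}\,f_\chi^{(k)}(\sigma)\longrightarrow f_\chi^{(k)}(0)
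\]
for almost every $\chi$. The second inequality in \eqref{two} dominates these functions by $CM(\log M)^k$, which is in $L^2$. The convergence therefore holds in $L^2$, and $f^{(k)}\in[f]$.
\end{proof}

The last ingredient is the Denjoy--Carleman theorem \cite[Theorem~19.11]{RudinRC}, in the following form. Let $(m_j)_{j\ge0}$ be a positive, logarithmically convex sequence with $\sum m_j^{-1/j}=\infty$. If $H\in C^\infty(\R)$ satisfies $|H^{(j)}|\le m_j$ and $H^{(j)}(0)=0$ for all $j\geq0$, then $H=0$. We apply it with the square root substitution familiar from Carleman's criterion for the Stieltjes moment problem.

\begin{proof}[Proof of Theorem~\ref{main}]
The implications $1\Rightarrow2\Rightarrow3$ are standard and hold for every $f\in\HH^2$. If $P_jf\to1$, the first coefficients $c_j$ of the polynomials $P_j$ satisfy $c_ja_1\to1$. So $a_1\neq0$, and \eqref{jensen} applied to $P_j$ gives
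\[
\int_{\T^\infty}\log|F|\,d\chi\le\log\|P_jf\|_2-\log|c_j|\longrightarrow\log|a_1|\,.
\]
Thus $f$ is outer. If $f$ is outer, equality holds throughout \eqref{jensen}. The difference between $\log|F_N|$ and the Poisson integral of its boundary values is then a non-positive, upper semicontinuous function on $\D^N$, subharmonic in each variable, which vanishes at the origin. It must vanish identically, so $F_N$ has no zeros. The equivalence $3\Leftrightarrow4$ is contained in Theorem~\ref{division}.

It remains to prove $3\Rightarrow1$. Let $g=\sum d_nn^{-s}\in\HH^2$ be orthogonal to $[f]$. Put $\lambda_n=a_n\overline{d_n}$ and
\[
H(x)=\sum_{n=1}^\infty\lambda_n\cos\big(x\sqrt{\log n}\big)\,,\qquad m_j=\sum_{n=1}^\infty|\lambda_n|(\log n)^{j/2}\,.
\]
By the Cauchy--Schwarz inequality, $(m_j)$ is logarithmically convex and $m_{2k}\le\|f^{(k)}\|_2\|g\|_2$. So $H$ is smooth and $|H^{(j)}|\le m_j$. The derivatives of odd order vanish at $0$ because $H$ is even. For those of even order, Proposition~\ref{derivatives} gives
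\[
H^{(2k)}(0)=\sum_{n=1}^\infty\lambda_n(-\log n)^k=\langle f^{(k)},g\rangle=0\qquad(k\ge0)\,.
\]
If $m_1=0$, then $H$ is constant and hence zero. Otherwise all the $m_j$ are positive, \eqref{carleman} gives $\sum m_j^{-1/j}=\infty$, and $H=0$ by the Denjoy--Carleman theorem. The mean value of $H$ over $\R$ is $\lambda_1$, and $a_1\ne0$, so $d_1=0$. We have shown that $1$ is orthogonal to $[f]^\perp$. Hence $1\in[f]$, and $[f]$ contains all Dirichlet polynomials.
\end{proof}

\begin{cor}\label{dilations}
Let $\varphi=\sum a_n\sqrt2\sin(\pi nx)$ satisfy $\sum|a_n|^2e^{c\sqrt{\log n}}<\infty$ for some $c>0$. Then $\varphi$ is complete if and only if $\sum a_nn^{-s}$ is zero-free. This applies, in particular, whenever $\varphi$ is H\"older continuous or of bounded variation on $[0,1]$.
\end{cor}

\begin{proof}
We have $\|f^{(k)}\|_2\le C\sup_{t\ge0}t^ke^{-c\sqrt t/2}\le C(4k/c)^{2k}$, which gives \eqref{carleman}. In the two particular cases, the periodic extension satisfies $\|\varphi(\cdot+h)-\varphi\|_{L^2(-1,1)}=O(|h|^\alpha)$ for some $\alpha>0$. Hence $\sum|a_n|^2n^\eps<\infty$ for $\eps<2\alpha$.
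\end{proof}

\begin{obs}
Applied to series supported on $\mathcal P_N$, the theorem gives a statement on the polydisc. A function $\sum c_\alpha z^\alpha$ with $\sum|c_\alpha|^2e^{c\sqrt{|\alpha|}}<\infty$ is cyclic in $H^2(\D^N)$ if and only if it has no zeros in $\D^N$. Without smoothness, not even outer functions need be cyclic when $N\ge2$ \cite[Section~4.4]{RudinP}.
\end{obs}

\section{The optimal decay of the coefficients}\label{sec:opt}

We now show that nothing has been lost in Theorem~\ref{main}. By a \emph{regular weight} we mean a non-decreasing function $\omega\colon[0,\infty)\to[0,\infty)$ such that $x\mapsto\omega(e^x)$ is convex. We write $\HH^2_\omega$ for the space of Dirichlet series with $\sum|a_n|^2e^{2\omega(\log n)}<\infty$.

\begin{teo}\label{sharp}
Let $\omega$ be a regular weight. Every zero-free series in $\HH^2_\omega$ is cyclic in $\HH^2$ if and only if
\begin{equation}\label{integral}
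\int_1^\infty\frac{\omega(t)}{t^{3/2}}\,dt=\infty\,.
\end{equation}
\end{teo}

For $\omega(t)=t^\beta$, the criterion is thus valid exactly when $\beta\ge\frac12$. The integral in \eqref{integral} is the one that governs quasi-analyticity for holomorphic functions in the disc, a subject that goes back to Carleson \cite{Carleson}. Necessity is accordingly a one-variable matter. We give the construction in full, using an infinite product of the kind introduced by Ingham \cite{Ingham}.

\begin{ej}\label{example}
Suppose that the integral in \eqref{integral} converges. The function
\[
\Omega(r)=2\omega(24r^2)+2\log(1+24r^2)
\]
is non-decreasing and unbounded, and $\int_1^\infty\Omega(r)r^{-2}dr<\infty$. In particular $\Omega(r)=o(r)$. For $j\ge1$ let $r_j=\inf\{r\ge1\colon\Omega(r)\ge j\}$. At most $\Omega(r)$ of these points are smaller than $r$, so $\sum1/r_j<\infty$. Put $\alpha_j=2e/r_j$, choose $J$ with $\sum_{j>J}\alpha_j\le1$, and define
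\[
E(\zeta)=e^{-\zeta}\prod_{j>J}\frac{1-e^{-\alpha_j\zeta}}{\alpha_j\zeta}\,.
\]
This is an entire function without zeros in $\C_+$. Write $\zeta_-=\max(-\re\zeta,0)$. The $j$-th factor has modulus at most $e^{\alpha_j\zeta_-}\min\big(1,2/(\alpha_j|\zeta|)\big)$, and the minimum is at most $1/e$ when $r_j\le|\zeta|$. For $|\zeta|\geq1$ this happens for at least $\Omega(|\zeta|)-J-1$ indices $j>J$. Hence
\begin{equation}\label{E}
|E(\zeta)|\le C\exp\big(2\zeta_--\Omega(|\zeta|)\big)\qquad(\zeta\in\C)\,.
\end{equation}

Let $g(z)=E(\zeta)$, where $\zeta=\frac{1+z}{1-z}$. This function is holomorphic on $\C\setminus\{1\}$, continuous on $\overline\D$ once we set $g(1)=0$, and has no zeros in $\D$. To estimate its Taylor coefficient $\hat g(k)$ for large $k$, put
\[
\delta=\sqrt{24/k}\,,\qquad\Omega_k=\Omega(1/\delta)=2\omega(k)+2\log(1+k)\,,\qquad\eta=2\Omega_k/k\,.
\]
Since $\Omega_k=o(\sqrt k)$, we have $2\eta\le\delta\le1$ for large $k$. We apply Cauchy's formula on the boundary of
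\[
U=\D\cup\{z\colon|z|<1+\eta,\ |z-1|>\delta\}\,,
\]
which has bounded length. On $\partial U$ we have $|z|\ge1$ and
\[
\zeta_-=\frac{|z|^2-1}{|z-1|^2}\le\frac{3\eta}{\delta^2}=\frac{\Omega_k}4\,.
\]
At each point of $\partial U$, either $|z-1|\le\delta$, and then $|\zeta|\ge1/\delta$, or $|z|=1+\eta$, and then $|z|^{-k}\le e^{-k\eta/2}=e^{-\Omega_k}$. In both cases \eqref{E} gives $|g(z)z^{-k}|\le Ce^{-\Omega_k/2}$. Therefore
\[
|\hat g(k)|\le C\,\frac{e^{-\omega(k)}}{1+k}\,.
\]

It follows that $f(s)=g(2^{-s})$ is a zero-free element of $\HH^2_\omega$. On the other hand, $g$ is the product of the singular inner function $e^{-\frac{1+z}{1-z}}$ and a bounded holomorphic function. So $f$ is not outer, and hence not cyclic.
\end{ej}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Example~\ref{example} gives the necessity of \eqref{integral}. For sufficiency, let $\psi(t)=t\omega'(t)$, where $\omega'$ is the right derivative. By regularity $\psi$ is non-decreasing, and by Fubini's theorem \eqref{integral} is equivalent to $\int_1^\infty\psi(t)t^{-3/2}dt=\infty$. In particular $\psi$ is unbounded, so $\tau_k=\inf\{t\ge1\colon\psi(t)\ge k\}$ is finite for every $k\geq1$. The function $t^ke^{-\omega(t)}$ is non-increasing for $t>\tau_k$, and is therefore bounded by $\tau_k^k$. Thus every $f\in\HH^2_\omega$ satisfies $\|f^{(k)}\|_2\le C\tau_k^k$. Since $\psi(t)\le1+\#\{k\colon\tau_k\le t\}$ for $t\ge1$, we have
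\[
\infty=\int_1^\infty\frac{\psi(t)}{t^{3/2}}\,dt\le2+2\sum_{k=1}^\infty\tau_k^{-1/2}\,.
\]
So \eqref{carleman} holds, and Theorem~\ref{main} applies.
\end{proof}

\section{Dilations of step functions}\label{sec:step}

In this last section we make the criterion explicit for functions with jumps. Write $e(\theta)=e^{2\pi i\theta}$. If $\varphi$ has bounded variation, an integration by parts shows that its coefficients in \eqref{unitary} are
\begin{equation}\label{stieltjes}
a_n=\frac{c(n)}n\,,\qquad c(n)=\int_{\R/\Z}e(n\theta)\,d\mu(\theta)\,,
\end{equation}
where $\mu$ is a non-zero constant multiple of the derivative of $\theta\mapsto\varphi(2\theta)$. A jump of $\varphi$ at $x$ corresponds to an atom of $\mu$ at $x/2$. By a step function we mean one with finitely many jumps; if these are all rational, then $c$ is periodic. For a finite set $S$ of primes, $\langle S\rangle$ denotes the set of integers whose prime factors all lie in $S$.

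\begin{teo}\label{step}
\begin{enumerate}
\item A complete function of bounded variation has no jump at an irrational point.
\item Let $\varphi$ be a step function with rational jumps, $m$ a period of $c$, and $S$ the set of primes dividing $m$. Then $\varphi$ is complete if and only if $R(s)=\sum_{d\in\langle S\rangle}a_dd^{-s}$ is zero-free and
\[
\sum a_nn^{-s}=R(s)\,L(s+1,\psi)
\]
for some Dirichlet character $\psi$ modulo $m$.
\end{enumerate}
\end{teo}

The second part is, in a slightly different form, due to Dan and Guo \cite{DG2}. We include a proof because both parts follow from one observation: the absence of zeros forces $c$ to be multiplicative on average over pairs of primes.

For $a$ coprime to $m$ and a bounded function $h$ on the primes, we write
\[
\E_{p\equiv a}\,h(p)=\lim_{x\to\infty}\bigg(\sum_{\substack{p\le x\\p\equiv a\,(m)}}\frac1p\bigg)^{-1}\sum_{\substack{p\le x\\p\equiv a\,(m)}}\frac{h(p)}p
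\]
whenever the limit exists. By Dirichlet's theorem the normalising sum diverges, so finitely many primes do not affect this mean. Given a finite set $S$ of primes and $w\in\D^S$, we put
\[
c_w(n)=\sum_{d\in\langle S\rangle}\frac{w(d)}d\,c(dn)\,.
\]

\begin{lem}\label{pairs}
Let $c$ be a bounded sequence such that $\sum\frac{c(n)}nn^{-s}$ is zero-free. Let $S$ and $w$ be as above, let $a,b$ be coprime to $m$, and let $|z_p|\le1$ for every prime $p$. Then $c_w(1)\ne0$ and
\begin{equation}\label{mean}
\E_{p\equiv a}\,\E_{q\equiv b}\Big[\big(c_w(1)c_w(pq)-c_w(p)c_w(q)\big)z_pz_q\Big]=0\,,
\end{equation}
provided that the inner mean exists for every $p$.
\end{lem}

\begin{proof}
Let $P$ and $Q$ be disjoint finite sets of primes outside $S$, and let $\Sigma_P$ and $\Sigma_Q$ be the sums of their reciprocals. For $u,v\in\D$, let $\Phi(u,v)$ be the value of the lift at the point with coordinates $w_p$ for $p\in S$, $uz_p$ for $p\in P$, $vz_p$ for $p\in Q$, and $0$ otherwise. Then $\Phi$ has no zeros in $\D^2$, so $c_w(1)=\Phi(0,0)\neq0$. Moreover,
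\[
|\Phi|\le\|c_w\|_\infty\prod_{p\in P\cup Q}\Big(1-\frac1p\Big)^{-1}\le\|c_w\|_\infty\,e^{2(\Sigma_P+\Sigma_Q)}\,.
\]
If $H$ is holomorphic on $\D^2$ and $\re H\ge0$, the coefficient of $uv$ in $H$ has modulus at most $2\re H(0,0)$. We apply this to $H=\log\|c_w\|_\infty+2(\Sigma_P+\Sigma_Q)-\log\Phi$. The coefficient of $uv$ in $\log\Phi$ is the value of $(\Phi\Phi_{uv}-\Phi_u\Phi_v)/\Phi^2$ at the origin, so we obtain
\[
\bigg|\sum_{p\in P}\sum_{q\in Q}\frac{c_w(1)c_w(pq)-c_w(p)c_w(q)}{pq}\,z_pz_q\bigg|\le C(1+\Sigma_P+\Sigma_Q)\,,
\]
with $C$ independent of $P$ and $Q$. Now let $P$ consist of the primes $p\equiv a$ up to $x$, and $Q$ of the primes $q\equiv b$ in $(x,y]$, omitting those in $S$. Divide by $\Sigma_P\Sigma_Q$, let $y\to\infty$, and then let $x\to\infty$.
\end{proof}

We also use Vinogradov's theorem that $\sum_{p\le x}e(p\beta)=o(x/\log x)$ for every irrational $\beta$ (see \cite[Chapter~21]{IK}). A congruence condition on $p$ can be detected with additive characters, which only shift $\beta$ by rational numbers. Together with partial summation, and with Dirichlet's theorem for rational $\beta$, this shows that
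\[
\rho_m(\beta):=\E_{p\equiv1}\,e(p\beta)
\]
exists for every real $\beta$ and vanishes when $\beta$ is irrational. Clearly $|\rho_m|\le1$, and $\rho_m(\beta)=e(\beta)$ if $m\beta\in\Z$.

\begin{proof}[Proof of Theorem~\ref{step}]
Let $\varphi$ be a complete function of bounded variation, so that Lemma~\ref{pairs} applies to the sequence $c$ in \eqref{stieltjes}. Fix an irrational number $\alpha$ and a modulus $m$. By dominated convergence, for each $d\ge1$,
\[
\kappa_d:=\E_{p\equiv1}\big[c(dp)e(-p\alpha)\big]=\int\rho_m(d\theta-\alpha)\,d\mu(\theta)\,.
\]
We use \eqref{mean} with $a=b=1$ and $z_p=e(-p\alpha)$. The sequence $c_w$ is again given by a finite measure $\mu_w$ as in \eqref{stieltjes}, namely an absolutely convergent combination of the images of $\mu$ under the maps $\theta\mapsto d\theta$. Hence
\[
\E_{q\equiv1}\big[c_w(pq)e(-q\alpha)\big]=\int\rho_m(p\theta-\alpha)\,d\mu_w(\theta)\,.
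\]
The integrand vanishes outside the set $\{\theta\colon p\theta-\alpha\in\Q\}$. Since $\alpha$ is irrational, these sets are pairwise disjoint as $p$ varies. So the integrals are absolutely summable in $p$, and the term $c_w(1)c_w(pq)$ contributes nothing to \eqref{mean}. What remains is
\[
\bigg(\sum_{d\in\langle S\rangle}\frac{w(d)}d\,\kappa_d\bigg)^2=0\,.
\]
As $S$ and $w$ are arbitrary, $\kappa_d=0$ for every $d$.

Now let $\theta_0$ be irrational. For each $d\geq1$ we apply this with $\alpha=d\theta_0$, and find that
\[
\sum_{\gamma\in\Q/\Z}\mu(\{\theta_0+\gamma\})\,\rho_m(d\gamma)=0
\]
for every $m$. Taking $m=j!$ and letting $j\to\infty$ gives $\sum_\gamma\mu(\{\theta_0+\gamma\})e(d\gamma)=0$. Averaging over $1\le d\le x$ and letting $x\to\infty$ we get $\mu(\{\theta_0\})=0$. This proves the first part.

For the second part, assume first that $\varphi$ is complete. Each $c_w$ has period $m$, so \eqref{mean} with $z_p=1$ says that $c_w(1)c_w(ab)=c_w(a)c_w(b)$ for all $a,b$ coprime to $m$. Thus $c_w/c_w(1)$ is a character of $(\Z/m\Z)^\times$. It depends continuously on $w\in\D^S$, and is therefore a fixed character $\psi$. Comparing coefficients in $w$ gives $c(dn)=c(d)\psi(n)$ for $d\in\langle S\rangle$ and $n$ coprime to $m$, which is the stated factorisation. The lift of $L(s+1,\psi)$ is $\prod_p(1-\psi(p)z_p/p)^{-1}$, which has no zeros. So a series with this factorisation is zero-free if and only if $R$ is. This finishes the proof of necessity, and Corollary~\ref{dilations} gives sufficiency.
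\end{proof}

We end with the answer to Kozlov's question.

\begin{cor}
Let $0<r\le1$. The function $\mathbf 1_{(0,r)}$ is complete if and only if $r\in\{\frac12,\frac23,1\}$.
\end{cor}

\begin{proof}
Up to a positive constant, $c(n)=1-\cos(\pi nr)$. If the function is complete, then $r$ is rational by Theorem~\ref{step}; write $r/2=h/m$ in lowest terms. Since $c\ge0$, the character $\psi$ must be principal. So $\cos(2\pi ah/m)=\cos(2\pi h/m)$, that is $a\equiv\pm1\pmod m$, for every $a$ coprime to $m$. This forces $m\in\{2,3,4,6\}$, which corresponds to $r=1,\frac23,\frac12,\frac13$.

In these four cases the factorisation does hold, because $c$ is even. The lifts of $R$ are, respectively,
\[
2\,,\qquad\frac32\,,\qquad1+z_1\,,\qquad\frac12+\frac{3z_1}{2(2-z_1)}+\frac{2z_2}{3-z_2}\,.
\]
The first three have no zeros in the open polydisc. The last one takes the value $\frac12$ at $(0,0)$ and $-\frac12$ at $(-1,-1)$, so it vanishes at $(-x,-x)$ for some $0<x<1$.
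\end{proof}

\end{document}
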